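\documentclass[letterpaper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title{Cluster Algebras and the Recognition of Mutation-Acyclic Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seven described the mutation classes of extended Dynkin diagrams by means of admissible quasi-Cartan companions. We describe the mutation class of every acyclic skew-symmetrizable matrix in terms of companions. We deduce that mutation-acyclicity can be decided in time polynomial in the size of the matrix and the binary length of its entries. Decidability was previously known for quivers with at most four vertices. We also bound the number of mutations needed to reach an acyclic matrix, and we show that deciding mutation-equivalence with a mutation-acyclic matrix is polynomially equivalent to graph isomorphism.
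\end{abstract}

\maketitle

\section{Introduction}

A cluster algebra is determined by a mutation class of skew-symmetrizable matrices. The classes closest to Kac-Moody algebras are those which contain an acyclic matrix, since such a matrix amounts to a generalized Cartan matrix with an acyclic orientation of its graph. The members of these classes are called \emph{mutation-acyclic}. In this paper we characterize them and show how to recognize them, with no restriction on size or type.

The link between the two kinds of matrices is the notion of a \emph{quasi-Cartan companion} of a skew-symmetrizable matrix $B$. This is a symmetrizable matrix $A$ with $A_{i,i}=2$ and $|A_{i,j}|=|B_{i,j}|$ for $i\ne j$. Barot, Geiss and Zelevinsky \cite{BGZ} characterized finite type through positive companions, and their criterion can be tested in polynomial time \cite{DC}. Seven introduced a sign condition on companions, called admissibility, and treated the affine type \cite[Theorem~3.1]{S1}. He showed that a connected diagram lies in the class of an extended Dynkin diagram exactly when it has an admissible semipositive companion of corank $1$ and avoids eight series of subdiagrams.

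For general acyclic classes, necessary conditions are known. Every mutation-acyclic matrix has an admissible companion \cite{S2}, and every mutation-acyclic quiver has a totally proper cyclic ordering \cite{FN,N}. Speyer and Thomas \cite{ST} characterized the sets of $c$-vectors relative to a given acyclic seed. The problem of deciding whether a given quiver is mutation-acyclic was solved for three vertices in \cite{ABBS,BBH}. A descent is also known for the classes of acyclic quivers with at least two arrows between any two vertices \cite{FT}. Recently Armstrong-Williams, Hirst, Jackson and Lee \cite{AHJL} solved the problem for four vertices, by a search through $O(h^{24})$ quivers, where $h$ is the largest multiplicity. They also proved that for four or more vertices no finite Boolean combination of polynomial inequalities can decide it.

Our first result describes every acyclic class (Theorem~\ref{th:char}). We refine admissibility by counting positive edges with signs instead of modulo $2$. Then $B$ lies in the class of an acyclic matrix $B^0$ if and only if it has a companion $A$ of this kind such that reflections transform $(A,B)$ into $(A^0,B^0)$. Here $A^0$ is the generalized Cartan matrix of $B^0$. There is no positivity assumption and no list of excluded subdiagrams.

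Our main result is that this condition can be tested, and $B^0$ found, in polynomial time (Theorem~\ref{th:poly}). The pair $(A,B)$ determines a Coxeter transformation, whose eigenvectors give a point in the chamber of a suitable unknown system of simple roots. We recover these roots by an accelerated form of Dyer's reduction \cite{Dy}. As further results, we determine the complexity of mutation-equivalence with a mutation-acyclic matrix (Theorem~\ref{th:equiv}) and bound the distance to an acyclic matrix (Theorem~\ref{th:length}). Mutation-equivalence of two matrices neither of which is mutation-acyclic is not treated here.

Section~\ref{sec:def} fixes the terminology, and Section~\ref{sec:main} contains the statements. Section~\ref{sec:pre} develops three independent tools, which are combined in Section~\ref{sec:proof}.

\section{Basic Definitions}\label{sec:def}

Let $B$ be an integer $n\times n$ matrix such that $DB$ is skew-symmetric, where $D=\mathrm{diag}(d_1,\dots,d_n)$ and the $d_i$ are positive integers. The mutation $\mu_k$ changes the signs in row and column $k$, and adds $\sgn(B_{i,k})\max(B_{i,k}B_{k,j},0)$ to every other entry $B_{i,j}$. \emph{Mutation-equivalence} is generated by mutations and relabelings of the indices. The \emph{diagram} $\Gamma(B)$ has an edge $i\to j$ of weight $|B_{i,j}B_{j,i}|$ whenever $B_{i,j}>0$. As in \cite{S1}, a \emph{cycle} is an induced cycle of the underlying graph. We call $B$ \emph{acyclic} if no cycle is oriented, and \emph{connected} if $\Gamma(B)$ is connected.

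Let $A$ be a (quasi-Cartan) companion of $B$. An edge $\{i,j\}$ is \emph{positive} if $A_{i,j}>0$. The companion is \emph{admissible} if the number of positive edges is odd on oriented cycles and even on non-oriented ones.

\begin{definition}
For a closed walk $Z$ in the underlying graph of $\Gamma(B)$, let $w_A(Z)$ be the number of positive edges traversed along their orientation, minus the number traversed against it. We say that $A$ is \emph{strongly admissible on a cycle} $Z$ if either $Z$ is oriented and has exactly one positive edge, or $Z$ is non-oriented and $w_A(Z)=0$. We call $A$ \emph{strongly admissible} if this holds on all cycles.
\end{definition}

For quivers, $w_A$ corresponds to the winding number of Fomin and Neville \cite{FN}, and the following form corresponds to their unipotent companion.

\begin{definition}
The \emph{Euler form} of $(A,B)$ is $\chi(x,y)=\frac12x^TD(A-B)y$ on $V=\RR^n$. We put $(x,y)=\chi(x,y)+\chi(y,x)$. For a basis $\beta=(\beta_1,\dots,\beta_n)$ with all $\chi(\beta_i,\beta_i)>0$, let
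\[
A(\beta)_{i,j}=\frac{\chi(\beta_j,\beta_i)+\chi(\beta_i,\beta_j)}{\chi(\beta_i,\beta_i)},\qquad
B(\beta)_{i,j}=\frac{\chi(\beta_j,\beta_i)-\chi(\beta_i,\beta_j)}{\chi(\beta_i,\beta_i)}.
\]
We say that $\beta$ \emph{realizes} this pair of matrices. It is \emph{triangular} if it can be ordered so that $\chi(\beta_j,\beta_i)=0$ for $j>i$. An \emph{acyclic basis} is a triangular basis, so ordered, for which $A(\beta)$ is a generalized Cartan matrix.
\end{definition}

For an acyclic basis, $B(\beta)$ is acyclic. The standard basis $e$ realizes $(A,B)$. Write $i\Rightarrow j$ if $i\ne j$ and $\chi(e_i,e_j)\neq0$. This orientation is obtained from $\Gamma(B)$ by reversing the positive edges.

If $A$ is strongly admissible, then $e$ is triangular. Otherwise a shortest closed $\Rightarrow$-path would be a cycle $Z$ whose positive edges are exactly those traversed against $\Gamma(B)$. If $Z$ is non-oriented, this gives $w_A(Z)\ne0$. If $Z$ is oriented, none or all of its edges are positive.

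Let $s_\gamma(x)=x-\frac{2(\gamma,x)}{(\gamma,\gamma)}\gamma$. For a triangular basis, ordered as above, the \emph{Coxeter transformation} $c=s_{\beta_1}\cdots s_{\beta_n}$ satisfies
\begin{equation}\label{eq:cox}
\chi(x,cy)=-\chi(y,x).
\end{equation}
Indeed, $s_{\beta_i}$ alters only the $i$-th coordinate, and the formula for this alteration is \eqref{eq:cox} with $x=\beta_i$. Since $\chi$ is non-degenerate, $c$ does not depend on the triangular basis.

\begin{definition}
An \emph{elementary move} reorders a basis, or replaces one vector $\beta_j$ by $s_{\beta_i}(\beta_j)$, where $i=j$ is allowed. Bases related by a sequence of elementary moves are \emph{reflection-equivalent}, and so are the pairs of matrices which they realize.
\end{definition}

Elementary moves preserve the lattice spanned by $\beta$, the group $W$ generated by the $s_{\beta_i}$, and the set $\bigcup_iW\beta_i$. If $A(\beta)$ is a generalized Cartan matrix, these are its root lattice, Weyl group and set of real roots. We use \cite{K} for their basic properties. Below, a \emph{root} is always a real root.

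\section{Main Results}\label{sec:main}

\begin{theorem}\label{th:char}
Let $B$ and $B^0$ be skew-symmetrizable $n\times n$ matrices. Suppose that $B^0$ is acyclic, and let $A^0$ be its companion without positive edges. The following are equivalent.
\begin{enumerate}
\item $B$ is mutation-equivalent to $B^0$.
\item $B$ has a strongly admissible companion $A$ such that $(A,B)$ is reflection-equivalent to $(A^0,B^0)$.
\item $B$ has a strongly admissible companion $A$ such that $(A,B)$ is realized, for the Euler form of $(A^0,B^0)$, by a basis of roots of $A^0$.
\end{enumerate}
When these hold, every strongly admissible companion of $B$ satisfies \textup{(2)} and \textup{(3)}.
\end{theorem}

It is essential to transform $A$ and $B$ together. Consider the quiver with arrows $1\rightrightarrows2\to3\to1$, $3\to4$ and $3\to5$, which is one of the excluded diagrams of \cite{S1}. The companion whose only positive edge is $\{1,2\}$ is strongly admissible and is integrally congruent to the Cartan matrix $D_4^{(1)}$. However, its Coxeter transformation has trace $1$, whereas the trace is $-1$ in type $D_4^{(1)}$.

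\begin{theorem}\label{th:poly}
There is a deterministic algorithm which decides whether a given skew-symmetrizable $n\times n$ matrix $B$ is mutation-acyclic and, if so, returns an acyclic matrix in its mutation class. Its running time is polynomial in $n$ and $\log h$, where $h=\max(2,\max_{i,j}|B_{i,j}|)$.
\end{theorem}

We make no attempt to optimize the degree of the polynomial.

\begin{theorem}\label{th:equiv}
Mutation-equivalent acyclic skew-symmetrizable matrices are related by a relabeling and by mutations at sources and sinks. Deciding mutation-equivalence of two matrices, at least one of which is mutation-acyclic, is equivalent to graph isomorphism under polynomial-time Turing reductions.
\end{theorem}

For quivers, the first assertion is due to Caldero and Keller \cite[Corollary~4]{CK}.

\begin{theorem}\label{th:length}
There is a polynomial $p$ such that every mutation-acyclic $n\times n$ matrix, with $h$ as above, can be made acyclic by at most $h^{p(n)}$ mutations.
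\end{theorem}

No bound polynomial in $\log h$ is possible. The descent of \cite{ABBS} shows that the oriented triangle with multiplicities $2,m,m+1$ needs at least $m-1$ mutations. In particular, the algorithm of Theorem~\ref{th:poly} cannot proceed one mutation at a time.

\section{Preliminary results}\label{sec:pre}

\subsection{Exceptional sequences}

Let $B^0$ be acyclic, with $B^0_{i,j}\ge0$ for $i<j$. We recall some facts from \cite{ST}. There is a finite-dimensional hereditary algebra over a finite field, with module category $\mathcal S$, for which $\sum_r(-1)^r\dim\Ext^r(X,Y)$ is the Euler form $\chi([X],[Y])$ of $(A^0,B^0)$. The simple modules correspond to the simple roots. Every indecomposable object $X$ of $D^b(\mathcal S)$ lies in some $\mathcal S[m]$, and we put $\lev X=m$.

An \emph{exceptional sequence} consists of indecomposable objects $X_i$ without self-extensions such that $\Ext^\bullet(X_j,X_i)=0$ for $j>i$. It is \emph{complete} if it has $n$ terms. Its classes then form a triangular basis of roots, and we say that the sequence realizes the corresponding pair of matrices. If $i<j$ and $\Ext^\bullet(X_i,X_j)\ne0$, we write $i\Rightarrow j$. This space is concentrated in a single degree $r_{ij}$.

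A term $X_k$ can be \emph{braided to the end}: it is placed last, and each later term $X_j$ is replaced by the object $X_j'$ in the triangle
\begin{equation}\label{eq:triangle}
X_j\longrightarrow X_j'\longrightarrow X_k[1-r_{kj}]^{\oplus a}\longrightarrow,
\qquad a=\dim_{\End X_k}\Ext^\bullet(X_k,X_j).
\end{equation}
The result is an exceptional sequence, with $[X_j']=s_{[X_k]}[X_j]$ and $\Ext^\bullet(X_i',X_j')\cong\Ext^\bullet(X_i,X_j)$. More generally, the braid group acts on exceptional sequences, lifting the Hurwitz action on their reflections.

By \cite[Theorem~1.1]{ST}, the sets of $c$-vectors of the seeds with initial matrix $B^0$ are exactly the sets of classes of those complete exceptional sequences which satisfy
\begin{equation}\label{eq:ST}
\lev X_i\in\{-1,0\},\qquad \Hom(X_i,X_j)=0=\Ext^{-1}(X_i,X_j)\quad(i\neq j).
\end{equation}
If $\beta$ is the basis of $c$-vectors of a seed, then the exchange matrix of that seed is $B(\beta)$ \cite{NZ,ST}. Moreover, $A(\beta)$ is an admissible companion of $B(\beta)$, and $\beta$ is reflection-equivalent to the simple roots \cite[Theorem~1.2, Corollary~1.4]{S2}.

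Call a complete exceptional sequence \emph{narrow} if all $r_{ij}$ belong to $\{1,2\}$. Sequences satisfying \eqref{eq:ST} are narrow. The \emph{rotation} of an exceptional sequence is obtained by braiding $X_1$ to the end and replacing it by $X_1[-2]$. Objects keep their labels under rotation.

\begin{lemma}\label{lem:rot}
Rotation replaces each edge $1\Rightarrow j$ of degree $r$ by an edge $j\Rightarrow1$ of degree $3-r$, and preserves the other edges and degrees. In particular, it preserves narrowness. If the sequence realizes $(A,B)$, its rotation realizes $(A',B)$, where $A'$ is obtained by changing the signs of the edges at $1$.
\end{lemma}

\begin{proof}
Since $\Ext^\bullet(X_j,X_1)=0$, the triangle \eqref{eq:triangle} shows that $\Ext^\bullet(X_j',X_1[-2])$ lies in degree $3-r$ and has the same dimension as $\Ext^r(X_1,X_j)$. Thus $\chi([X_j'],[X_1])=-\chi([X_1],[X_j])$, while $\chi([X_1],[X_j'])=0$. The assertions follow.
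\end{proof}

\begin{lemma}\label{lem:narrow}
If a narrow sequence realizes $(A,B)$, then $B$ is mutation-equivalent to $B^0$. More precisely, shifts of the whole sequence, reorderings and rotations transform it into a sequence satisfying \eqref{eq:ST}. If $B$ is connected, $O(n^2)$ rotations suffice.
\end{lemma}

\begin{proof}
Shift the sequence so that its least level is $0$. There are indecomposable objects $T_i$ with
\[
\Ext^\bullet(T_i,X_j)=0\quad(j\ne i),\qquad \Hom(T_i,X_i)\ne0.
\]
To obtain $T_i$, move $X_i$ to the last place by the braid moves which leave the other terms unchanged. This gives a map $T_i\to X_i$ whose cone is built from the $X_j$ with $j>i$, so $\Hom(T_i,X_i)\cong\End T_i$. By heredity, $\lev X_i-\lev T_i\in\{0,1\}$.

If $i\Rightarrow j$, then $\lev X_i-\lev X_j\in\{r_{ij}-1,r_{ij}\}\subset\{0,1,2\}$. We may therefore reorder the sequence so that the levels weakly decrease. If $\lev X_1\ge2$, rotate. By \eqref{eq:triangle}, the level of $X_j'$ is $\lev X_j$ or $\lev X_1+1-r_{1j}$, so all levels remain non-negative. The objects $T_j$ with $j\ne1$ retain their defining properties. We replace $T_1$ by $X_1[-2]$, which has smaller level.

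Thus $\sum\lev T_i$ decreases, and it is at least $-n$. Repeating the step, we reach a narrow sequence with levels in $\{0,1\}$, whose shift by $-1$ satisfies \eqref{eq:ST}. If $B$ is connected, the initial levels are at most $2n$, which bounds the number of rotations.
\end{proof}

Related comparisons of derived and cluster equivalence appear in \cite{AO}. For a cycle $Z$ in the graph of an exceptional sequence, with a direction of traversal, put $\deg Z=\sum\pm(r_{ij}-1)$. The sum is over the edges $i\Rightarrow j$ of $Z$, with the sign $+$ for those traversed from $i$ to $j$.

\begin{lemma}\label{lem:cycle}
We have $|\deg Z|\le1$. If exactly one edge is traversed against $\Rightarrow$, then $\deg Z\in\{-1,0\}$.
\end{lemma}

\begin{proof}
Discard the objects outside $Z$ and use induction on the length of $Z$. If every vertex is a source or a sink for $\Rightarrow$, then the second assertion is vacuous, and we rotate once. This preserves $\deg Z$ by Lemma~\ref{lem:rot}. So we may assume that $Z$ contains a path $i\Rightarrow k\Rightarrow j$.

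Braid $X_k$ to the end and delete it. Only $X_j$ changes. The space $\Ext^\bullet(X_i,X_k[1-r_{kj}])$ lies in degree $q=r_{ik}+r_{kj}-1$. If $Z$ has at least four vertices, \eqref{eq:triangle} shows that the path is replaced by an edge $i\Rightarrow j$ of degree $q$, and that nothing else changes. The shorter cycle has the same degree and inherits the extra hypothesis, so induction applies.

If $Z$ is a triangle, then $r_{ij}\in\{q,q+1\}$. Otherwise the long exact sequence of \eqref{eq:triangle} would make $\Ext^\bullet(X_i,X_j')$ non-zero in two degrees. Traversing $Z$ in the order $i,k,j$, we get $\deg Z=q-r_{ij}\in\{-1,0\}$.
\end{proof}

\subsection{The axis of the Coxeter transformation}

In this subsection $\chi$ has an acyclic basis $\alpha$ such that $A(\alpha)$ is connected and not of finite type. We define a family of linear forms $\theta_s$, $s\in\RR$, called the \emph{axis}.

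Suppose that $A(\alpha)$ is indefinite. By Ringel's theorem \cite{R1}, $c$ has a simple eigenvalue $\rho>1$ which exceeds the moduli of all its other eigenvalues. The same holds for $c^{-1}$, with the same $\rho$, because $c$ preserves $\chi$. As $\rho^{-m}c^m$ tends to a projection of rank one, there are linear forms $\theta^\pm$ with
\begin{equation}\label{eq:limit}
\lim_{m\to\infty}\rho^{-m}\chi(x,c^my)=\theta^-(x)\theta^+(y),\qquad \theta^\pm\circ c=\rho^{\pm1}\theta^\pm.
\end{equation}
We put $\theta_s=\rho^{-s}\theta^++\rho^s\theta^-$.

Suppose that $A(\alpha)$ is affine, with primitive positive radical vector $\delta$. By \eqref{eq:cox}, $\ker(c-1)=\RR\delta$. The map $c$ has finite order on $V/\RR\delta$ and infinite order on $V$ \cite{Sp}. Hence it has one Jordan block for the eigenvalue $1$, of size $2$. Choose $\theta_0$ with $\theta_0\circ(c-1)^2=0$ and $\partial:=\theta_0\circ(c-1)\ne0$, and put $\theta_s=\theta_0-s\partial$.

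In both cases, \emph{the axis is determined by $\chi$ alone}, up to a non-zero factor and a translation of $s$.

Write $s_i=s_{\alpha_i}$ and $\pi_i=s_1\cdots s_{i-1}(\alpha_i)$. The $\pi_i$ form a basis, and they are the positive roots made negative by $c^{-1}$. All words $(s_1\cdots s_n)^m$ are reduced \cite{Sp}, so $c^m\pi_i$ is positive for $m\ge0$ and negative for $m<0$. A positive root which is not of the form $\pm c^m\pi_i$ has its whole $c$-orbit positive, and we call it \emph{regular}.

Put $\hat\pi_i=\pi_i/\sqrt{\chi(\alpha_i,\alpha_i)}$ and $a_{ij}=\sqrt{A(\alpha)_{i,j}A(\alpha)_{j,i}}$ for $i\ne j$. Thus $a_{ij}\ge1$ for adjacent vertices. Expanding $s_{i+1}\cdots s_ns_1\cdots s_{i-1}(\alpha_i)$ as a telescoping sum and applying $s_1\cdots s_i$ gives the mesh relation
\begin{equation}\label{eq:mesh}
\hat\pi_i+c\hat\pi_i=\sum_{j>i}a_{ij}\hat\pi_j+\sum_{j<i}a_{ij}c\hat\pi_j.
\end{equation}

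\begin{lemma}\label{lem:axis}
After multiplying the axis by $-1$ if necessary, there are real numbers $\sigma_1,\dots,\sigma_n$ with the following properties.
\begin{enumerate}
\item[(i)] $\theta_s(c^m\pi_i)$ has the sign of $\sigma_i+m-s$.
\item[(ii)] If $i<j$ are adjacent, then $\sigma_i\le\sigma_j$.
\item[(iii)] Let $\gamma$ be regular. In the indefinite case $\theta^\pm(\gamma)\geq0$. In the affine case $\theta_s(\gamma)>0$.
\end{enumerate}
In the indefinite case we also have $\theta^+(\pi_i)/\theta^-(\pi_i)=-\rho^{2\sigma_i}$ and $a_{ij}\le\rho^{1/2}+\rho^{-1/2}$.
\end{lemma}

\begin{proof}
Case 1. \emph{$A(\alpha)$ is indefinite.} Choose a linear form $\xi$ which is positive on $\alpha$ and non-zero on the eigenvectors for $\rho^{\pm1}$. Then $\xi^\pm=\lim\rho^{-m}\xi\circ c^{\pm m}$ is a non-zero multiple of $\theta^\pm$, and it is non-negative on regular roots. We have $\xi^+(\pi_i)\ge0\ge\xi^-(\pi_i)$. These inequalities are strict, since by \eqref{eq:mesh} a zero value would spread to all neighbors.

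For $m\geq1$ we have $\chi(\pi_1,c^m\pi_1)=-\chi(c^{m-1}\pi_1,\alpha_1)\le0$, because $\chi(\cdot,\alpha_1)$ is a positive multiple of the first coordinate. Hence $\theta^-(\pi_1)\theta^+(\pi_1)<0$. After a common sign change, $\theta^\pm$ are therefore positive multiples of $\xi^\pm$. This proves (iii). Put $v_i^\pm=\pm\theta^\pm(\hat\pi_i)>0$, and define $\sigma_i$ by $\rho^{2\sigma_i}=v_i^+/v_i^-$. Then (i) holds.

For adjacent $i,j$ put
\[
x_{ij}=\rho^{-\sgn(j-i)/2}\,v_j^+/v_i^+,\qquad y_{ij}=\rho^{\sgn(j-i)/2}\,v_j^-/v_i^-.
\]
Then $x_{ji}=1/x_{ij}$ and $y_{ji}=1/y_{ij}$. With $\lambda=\rho^{1/2}+\rho^{-1/2}$, the relation \eqref{eq:mesh} gives
\[
\sum_ja_{ij}x_{ij}=\sum_ja_{ij}y_{ij}=\lambda\quad\text{for every }i.
\]
In particular $a_{ij}^2=(a_{ij}x_{ij})(a_{ji}x_{ji})\le\lambda^2$.

Let $\kappa\geq 1$ be the maximum of $x_{ij}/y_{ij}$ over ordered adjacent pairs, so that all these ratios lie in $[\kappa^{-1},\kappa]$. We claim that $\kappa\le\rho$. Assume that $\kappa>1$ is attained at $(i,j)$, and write $a=a_{ij}$ and $y=y_{ij}$. Comparing the remaining terms of the two sums at $i$, and then at $j$, we get
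\[
\lambda-ay\le\kappa(\lambda-a\kappa y),\qquad
\lambda-\frac{a}{\kappa y}\le\kappa\Bigl(\lambda-\frac ay\Bigr).
\]
Thus $a(\kappa+1)y\le\lambda$ and $a(\kappa+1)/(\kappa y)\le\lambda$. Multiplying, we obtain $(\kappa+1)^2/\kappa\le(\rho+1)^2/\rho$, which proves the claim. For adjacent $i<j$ we now have $\rho^{2(\sigma_j-\sigma_i)-1}=x_{ij}/y_{ij}\ge\rho^{-1}$. This is (ii).

Case 2. \emph{$A(\alpha)$ is affine.} The numbers $v_i=\partial(\hat\pi_i)$ satisfy $2v_i=\sum_ja_{ij}v_j$, so after a sign change they are all positive. Define $\sigma_i$ by $\theta_0(\hat\pi_i)=\sigma_iv_i$. Then $\theta_s(c^m\hat\pi_i)=(\sigma_i+m-s)v_i$, which gives (i).

Put $F_{ij}=\sigma_j-\sigma_i-\frac12\sgn(j-i)$. By \eqref{eq:mesh}, $\sum_ja_{ij}v_iv_jF_{ij}=0$ for every $i$. If the graph is a tree, it follows that $F$ vanishes on all edges. Otherwise the graph is a simply-laced cycle and $v$ is constant. Then $F$ is constant along the cycle, and averaging gives $|F_{ij}|\le\frac12$. This proves (ii).

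Let $q$ be the order of $c$ on $V/\RR\delta$. Then $c^q\pi_1=\pi_1+k\delta$ with $k\ge0$, and $k\theta_s(\delta)=q\partial(\pi_1)>0$. So $\theta_s(\delta)>0$. If $\gamma$ is regular, positivity of its orbit forces $c^q\gamma=\gamma$. Hence $\partial(\gamma)=0$, and $\theta_s$ is constant on the orbit. The sum of the orbit is a positive multiple of $\delta$, which proves (iii).
\end{proof}

\begin{proposition}\label{prop:axis}
Suppose that $s\notin\bigcup_i(\sigma_i+\ZZ)$. Then there is an acyclic basis $\alpha'$, reflection-equivalent to $\alpha$, on which $\theta_s$ is positive. The matrix $B(\alpha')$ is obtained from $B(\alpha)$ by a relabeling and by mutations at sources and sinks. The numbers $\sigma_i'$ of $\alpha'$ lie in $(s,s+1)$ and, up to order, are congruent to the $\sigma_i$ modulo $\ZZ$.
\end{proposition}

\begin{proof}
The basis $(s_1\alpha_2,\dots,s_1\alpha_n,-\alpha_1)$ is acyclic, and its matrix is the mutation of $B(\alpha)$ at the source $1$. Its roots $\pi$ are $\pi_2,\dots,\pi_n,c\pi_1$. So Lemma~\ref{lem:axis} holds for it with the same sign of the axis and with the numbers $\sigma_2,\dots,\sigma_n,\sigma_1+1$. Applying the inverse of this operation repeatedly, we arrange that all $\sigma_i<s$.

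By (ii), exchanges of consecutive orthogonal vectors put the $\sigma_i$ in weakly increasing order. Such exchanges do not alter the roots $\pi_i$. If $\sigma_1<s$, apply the operation above, and repeat. We end with $s<\sigma_i<s+1$ for all $i$.

For this basis, by (i) and (iii), $\theta_s$ is non-negative on all positive roots. It can vanish only in the indefinite case, on roots killed by both $\theta^+$ and $\theta^-$. Let $J=\{i:\theta_s(\alpha_i)=0\}$, and let $V_J$ be the span of the $\alpha_i$ with $i\in J$. It is the span of the roots killed by both forms, so $cV_J=V_J$. The reflection $s_j$ occurs once in $c$, and no other factor changes the $j$-th coordinate. By descending induction on $j$, each $s_j$ preserves $V_J$, and fixes it pointwise if $j\notin J$. Thus no edge joins $J$ to its complement. Since $\theta_s\ne0$, connectedness gives $J=\emptyset$.
\end{proof}

The use of $\theta^\pm$ to distinguish regular roots goes back to \cite{PT}, and the axis in the Tits cone is studied in \cite{M}. Factorizations of $c$ along the walls of an axial chamber were obtained for affine groups in \cite{PS} and in rank three in \cite{DPS}. The general question is raised in \cite{P}.

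\subsection{Finding the simple roots}

\begin{proposition}\label{prop:reduce}
Let $A$, $D$ and an integral linear form $\theta$ on $\ZZ^n$ be given. Suppose that the standard basis is reflection-equivalent to a basis $\alpha$ such that $A(\alpha)$ is a generalized Cartan matrix and all $\theta(\alpha_i)>0$. Then $\alpha$ can be computed, up to order, in time polynomial in the binary length of the input.
\end{proposition}

Put $H=\max(2,\max_i|\theta(e_i)|)$. A root $x$ is positive exactly when $\theta(x)>0$, and its $\alpha$-coordinates are at most $|\theta(x)|$ in absolute value. By Cramer's rule, the standard coordinates of the $\alpha_i$ are at most $n!H^n$ in absolute value. Hence all roots with $|\theta(x)|\le H$ have polynomial binary length.

Dyer's method \cite{Dy} lowers roots by reflecting them in one another. It can require exponentially many reflections, and the next lemma avoids this.

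\begin{lemma}\label{lem:game}
In this situation, let $\beta_1,\dots,\beta_r,x_0$ be linearly independent positive roots on which $\theta\le H$. Suppose that $(\beta_i,\beta_j)\le0$ for $i\ne j$, and put $L=\theta(x_0)/2$. In polynomial time one can find $x$ in the orbit of $x_0$ under $\langle s_{\beta_1},\dots,s_{\beta_r}\rangle$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $(x,\beta_i)\le0$ for all $i$, and $L<\theta(x)\le\theta(x_0)$;
\item[(b)] $\theta(x)>L\ge\theta(s_{\beta_i}x)$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p_j(x)=2(\beta_j,x)/(\beta_j,\beta_j)\in\ZZ$. The numbers $C_{ji}=p_j(\beta_i)$ form a generalized Cartan matrix. For a set $K$ of indices, let $W_K$ be the corresponding group, and call $x$ \emph{$K$-reduced} if $p_j(x)\le0$ for all $j\in K$. We say that $x$ is \emph{lowered} when a non-negative integer combination of the $\beta_i$ is subtracted from it. We use two standard facts (cf.\ \cite[Proposition~3.12]{K}). A $K$-reduced element of $W_Kx$ is obtained by lowering $x$. If $j\in K$ and $p_j(x)>0$, then applying $s_{\beta_j}$ decreases by one the number of positive roots $\gamma$ of $K$ with $(x,\gamma)>0$.

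Step 1. \emph{Let $K$ be connected of finite or affine type, and let $L<\theta(x)\le H$. In polynomial time we can either reach \textup{(b)} or lower $x$ to a $K$-reduced element of $W_Kx$ on which $\theta>L$.}

In finite type there are $O(n^2)$ roots, so single reflections suffice. Let $K$ be affine with radical vector $\delta$, and assume that $x$ is not $K$-reduced. Put $\ell=(x,\delta)$, and let $K_0$ be $K$ with one vertex removed. The coordinates of $\delta$ are at most $6$, and the roots of $K$ are stable under adding $\pm6\delta$ \cite[Proposition~6.3]{K}. For $j\in K_0$, the element $t_j=s_{\beta_j}s_{\beta_j+6\delta}$ has a word of length $O(n)$, found by lowering $\beta_j+6\delta$ to a simple root. Put $\gamma_j=12\beta_j/(\beta_j,\beta_j)$. The $t_j$ commute, and a direct calculation gives
\begin{equation}\label{eq:trans}
\Bigl(\prod_jt_j^{m_j}\Bigr)x=x+\ell\gamma-\Bigl((x,\gamma)+\frac\ell2(\gamma,\gamma)\Bigr)\delta,
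\qquad\gamma=\sum_jm_j\gamma_j.
\end{equation}

Suppose that $\ell<0$. Solve $(x+\ell\gamma,\beta_i)=0$, $i\in K_0$, for rational $m_j$, and round these to integers. The resulting vector $y$ in \eqref{eq:trans} satisfies $|(y,\beta_i)|\le3|\ell|\sum_{j\in K_0}|C_{ji}|=O(|\ell|)$ for $i\in K_0$. Every positive root of $K$ is $\bar\gamma+k\delta$, where $\bar\gamma$ is one of $O(n^2)$ vectors supported on $K_0$ with bounded coordinates, and $k\ge0$ has denominator at most $6$. Its pairing with $y$ is positive only if $k=O(n)$. So $O(n^3)$ further reflections make $y$ $K$-reduced.

Suppose that $\ell\ge0$. Note that $\theta(\delta)>0$. If $\ell>0$, then $\theta(t_j^mx)$ is quadratic in $m$ with negative leading coefficient. If $\ell=0$, it is linear and non-constant for some $j\in K_0$. In either case we find $m\in\ZZ$ of polynomial binary length with $\theta(t_j^mx)\le L$.

We have thus found a word $g$ such that $gx$ is $K$-reduced or $\theta(gx)\le L$. The word may be exponentially long, but \eqref{eq:trans} evaluates any intermediate vector in polynomial time. If $\theta(gx)\le L$, bisection along the word gives (b).

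Step 2. \emph{The algorithm.} Start with $x=x_0$ and work in rounds, each beginning with $J=\emptyset$. If all $p_j(x)\le0$, stop with (a). Otherwise add to $J$ an index $j$ with $p_j(x)>0$, and consider the component of $J$ containing $j$. If it is of finite or affine type, apply Step 1 to it. Then $x$ is $J$-reduced, and the round continues. If it is indefinite, replace $x$ by $s_{\beta_j}x$ and end the round. We stop as soon as (b) occurs. Until then $x$ is only ever lowered, and each round takes polynomial time.

Step 3. \emph{The number of rounds is polynomial.} At the end of a completed round, $J$ contains a minimal connected indefinite subset $K$. Assign the round to such a subset. These subsets are of hyperbolic type. Hyperbolic matrices have size at most $10$, and only finitely many have size at least $3$ \cite{Ca}. So there are $O(n^{10})$ possible sets $K$.

There are an absolute constant $\varepsilon>0$ and positive integers $z_j$, $j\in K$, of polynomial binary length, such that
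\[
\sum_{j\in K\setminus\{i\}}z_j|C_{ji}|\ge(2+\varepsilon)z_i\qquad(i\in K).
\]
For $|K|\ge3$ this follows from finiteness and \cite[Theorem~4.3]{K}. For $K=\{1,2\}$ we have $C_{12}C_{21}\geq5$, and we take $z_1=5|C_{21}|$ and $z_2=11$.

Let $f=\sum_{j\in K}z_jp_j$. Suppose that $x$ is lowered to $x'=x-\sum_iu_i\beta_i$. Put $N_j=\sum_{i\ne j}|C_{ji}|u_i$ and $S=\sum_{j\in K}z_jN_j$. Then $S\ge(2+\varepsilon)\sum_{j\in K}z_ju_j$, so
\[
f(x')-f(x)=S-2\sum_{j\in K}z_ju_j\ge\varepsilon'S,\qquad\varepsilon'=\frac{\varepsilon}{2+\varepsilon}.
\]
Hence $f$ never decreases during the algorithm.

Now let $x$ and $x'$ be the first and last vectors of a round assigned to $K$. Each $p_j$ with $j\in K$ is positive at one moment of the round and non-positive at a later moment. In particular $u_j>0$, and so $S>0$. Over any part of the round, $p_j$ increases by at most $N_j$. Therefore $-p_j(x)\le N_j$ and $p_j(x')\le N_j$, and
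\[
f(x')-f(x)\ge\max\{1,\,-\varepsilon'f(x),\,\varepsilon'f(x')\}.
\]
Along the rounds assigned to $K$, the integer $f$ thus approaches zero geometrically while it is negative, and grows geometrically once it is positive. Since $f$ has polynomial binary length throughout, there are polynomially many such rounds.
\end{proof}

\begin{lemma}\label{lem:two}
Let $x$ and $\beta$ be distinct positive roots with $s_\beta x$ negative. In polynomial time one can find positive roots $\gamma_1,\gamma_2$, obtained from $x,\beta$ by elementary moves, such that $\theta(\gamma_1)+\theta(\gamma_2)\le\theta(\beta)$.
\end{lemma}

\begin{proof}
Define $x_m$ for $m\in\ZZ$ by $x_0=x$, $x_1=\beta$ and $x_{m+1}=-s_{x_m}x_{m-1}$. Then $(x_m,x_{m+1})=(x,\beta)>0$, and
\[
x_{m+2}+x_{m-2}=(q-2)x_m,\qquad q=\frac{4(x,\beta)^2}{(x,x)(\beta,\beta)}\in\ZZ.
\]
Some $x_m$ is negative. If $q\le3$, then $x_m=-x_0$ for some $m\in\{3,4,6\}$. If $q\ge4$, there are infinitely many distinct $x_m$, and $s_\beta x_{1+m}=-x_{1-m}$, while $s_\beta$ makes only finitely many positive roots negative.

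Take consecutive terms $x_m,x_{m+1}$ of opposite signs, and let $\gamma_1,\gamma_2$ be the corresponding positive roots. They satisfy $(\gamma_1,\gamma_2)<0$, so they are the simple roots of a system of rank two in which $x$ and $\beta$ are positive roots. The root $\beta$ is not simple there, because $s_\beta x$ is negative. So both of its coefficients are at least $1$, which gives the inequality.

For $q=4$ the even and odd terms form arithmetic progressions, and $m$ is found by division. For $q>4$ the coefficients of $\beta$ are exponential in $|m|$, so $|m|=O(\log\theta(\beta))$, and we search in both directions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
We maintain a basis $\beta$ of positive roots, starting from the vectors $\pm e_i$. A \emph{pass} sorts it by increasing $\theta$. Then, for $r=1,\dots,n-1$, it applies Lemma~\ref{lem:game} to $\beta_1,\dots,\beta_r$ and $x_0=\beta_{r+1}$.

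In case (a), replace $\beta_{r+1}$ by $x$ and go on to the next $r$. In case (b), if $s_{\beta_i}x$ is positive, substitute it for $\beta_{r+1}$. If it is negative, replace $\beta_i,\beta_{r+1}$ by the roots which Lemma~\ref{lem:two} gives for $x,\beta_i$. These satisfy
\[
\theta(\gamma_1)\theta(\gamma_2)\le\theta(\beta_i)^2/4\le\theta(\beta_i)\theta(\beta_{r+1})/4.
\]
After case (b), begin a new pass.

The values $\theta(\beta_i)$ remain at most $H$. Their product never increases, and it is at least halved before each new pass. So after $O(n\log H)$ passes we have $(\beta_i,\beta_j)\le0$ for all $i\ne j$. Then $\alpha$ and $\beta$ are simple systems with the same roots and the same positive roots. Hence they coincide up to order.
\end{proof}

Even if the hypothesis of Proposition~\ref{prop:reduce} fails, every change of basis made by this procedure is a composition of elementary moves.

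\section{Proofs of Main Results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{th:char}}

A diagram may have exponentially many cycles, so we prove a stronger statement. Call a set $\mathcal Z$ of cycles \emph{generating} if it generates the first integral homology group of the underlying graph.

\begin{proposition}\label{prop:char}
Let $B^0$ be acyclic, and let $\mathcal Z$ be a generating set of cycles in $\Gamma(B)$.
\begin{enumerate}
\item[(i)] If $B$ is mutation-equivalent to $B^0$, then $B$ has a strongly admissible companion. Moreover, $(A,B)$ is reflection-equivalent to $(A^0,B^0)$ for every companion $A$ which is strongly admissible on $\mathcal Z$.
\item[(ii)] If $A$ is strongly admissible on $\mathcal Z$ and $(A,B)$ is realized by a triangular basis of roots of $A^0$, then $B$ is mutation-equivalent to $B^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a companion $A$, let $\epsilon^A_{ij}$ be $1$ on positive edges and $0$ on the others. Suppose that an exceptional sequence realizes $(A,B)$. Then $r_{ij}-1-\epsilon^A_{ij}$ is even for each edge $i\Rightarrow j$, and the sequence is narrow exactly when all these numbers vanish. Their signed sum around a cycle $Z$ is $\deg Z+w_A(Z)$, because $\Rightarrow$ reverses the positive edges.

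(i) Take a seed with exchange matrix $B$. Its $c$-vectors are the classes of a narrow sequence realizing a pair $(A',B)$, where $A'$ is admissible. By Lemma~\ref{lem:cycle}, $|w_{A'}(Z)|=|\deg Z|\le1$ for every cycle $Z$. Together with admissibility, this shows that $A'$ is strongly admissible.

We pass from $A'$ to $A$ by the usual argument for compatible cuts (cf.\ \cite{HI,Pr}). The functions $w_A$ and $w_{A'}$ agree on $\mathcal Z$, hence on all closed walks. So there are integers $m_i\ge0$ with $\epsilon^A_{ij}-\epsilon^{A'}_{ij}=m_i-m_j$ for all edges $i\to j$. It follows that $m_i\ge m_j$ whenever $i\Rightarrow j$ in our sequence. If $m\ne0$, the first object $X_k$ with $m_k$ maximal can therefore be moved to the front. Rotate. By Lemma~\ref{lem:rot}, the same relation holds for the new companion, with $m_k$ decreased by $1$.

We eventually reach a narrow sequence realizing $(A,B)$. Rotations act on classes by elementary moves, so its classes are reflection-equivalent to the simple roots.

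(ii) Order the given basis $\beta$ triangularly. By \eqref{eq:cox}, $s_{\beta_1}\cdots s_{\beta_n}=c$. The Hurwitz action is transitive on the factorizations of a Coxeter element into $n$ reflections \cite[Theorem~1.4]{IS}. Applying a suitable braid to the simple modules, and shifting individual terms, we obtain an exceptional sequence with classes $\beta_i$.

Let $Z\in\mathcal Z$. If $Z$ is non-oriented, then $w_A(Z)=0$, so $\deg Z$ is even, and $\deg Z=0$ by Lemma~\ref{lem:cycle}. If $Z$ is oriented, traverse it along its arrows. Then $w_A(Z)=1$, and exactly one edge is traversed against $\Rightarrow$. So $\deg Z$ is odd, and $\deg Z=-1$ by the same lemma.

Thus the even numbers $r_{ij}-1-\epsilon^A_{ij}$ have zero signed sum around every closed walk. They are therefore the differences of a function on the vertices with even values, and we can make them all vanish by even shifts of the objects. The resulting sequence is narrow and still has the classes $\beta_i$. Lemma~\ref{lem:narrow} completes the proof.
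\end{proof}

The set of all cycles is generating, since a simple closed walk can be split along its chords. So part (i) gives (1)$\Rightarrow$(2) and the last assertion of Theorem~\ref{th:char}. The implication (2)$\Rightarrow$(3) is immediate. Strong admissibility implies triangularity, so part (ii) gives (3)$\Rightarrow$(1). \qed

\subsection{Proof of Theorem~\ref{th:poly}}

We may assume that $B$ is connected. Computing $D$ along a spanning tree, we take $d_i\le h^{O(n)}$.

Step 1. \emph{Find a companion.} Split the fundamental closed walks of the spanning tree along chords. A walk of length $k$ yields at most $k-2$ cycles, so we obtain a generating set $\mathcal Z$ of $O(n^3)$ cycles.

Strong admissibility on $\mathcal Z$ prescribes the signed sums of $\epsilon^A$ on these cycles, hence on the fundamental walks. There is a unique integer function $\epsilon^0$ on the edges which vanishes on the tree and has the prescribed sums on the fundamental walks. Check that it has the prescribed sums on $\mathcal Z$. The required companions then come from the integer solutions of
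\[
0\le\epsilon^0_{ij}+m_i-m_j\le1\qquad\text{for all edges }i\to j,
\]
the middle term being $\epsilon^A_{ij}$. This system is solved by a shortest path computation. Choose one such companion $A$. Reject if there is none, or if the standard basis is not triangular for $(A,B)$.

By Proposition~\ref{prop:char}, a mutation-acyclic matrix is not rejected, since the proof of part (i) realizes $(A,B)$ by an exceptional sequence. By the same proposition, a matrix which passes this step satisfies:

\smallskip
$(*)$ \emph{$B$ is mutation-acyclic if and only if $e$ is reflection-equivalent to an acyclic basis $\alpha$. For every such basis, $B$ is mutation-equivalent to $B(\alpha)$.}
\smallskip

Step 2. \emph{Suppose that $DA$ is positive definite.} By $(*)$, $B$ is mutation-acyclic if and only if it is of finite type. By \cite[Theorem~1.2]{BGZ}, a matrix with a positive companion is of finite type exactly when all its cycles are oriented. This can be tested in polynomial time (cf.\ \cite{DC}). Indeed, a non-oriented cycle exists exactly when there are edges $i\leftarrow k\to j$, with $i\ne j$, such that $i$ and $j$ remain connected after deleting $k$ and its other neighbors. The Cartan-Killing type is determined by $n$, $\det A$ and the multiset of the $d_i$. We return any acyclic matrix of this type.

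Step 3. \emph{Suppose that $DA$ is not positive definite.} Call a real number \emph{moderate} if its absolute value lies between $h^{-p(n)}$ and $h^{p(n)}$. Here and below, $p$ is a polynomial independent of $B$, which may be enlarged from line to line.

Assume for the moment that $B$ is mutation-acyclic. Then the axis exists and can be computed from $\chi$. In the affine case, we take $\theta_0$ integral with coordinates bounded by $h^{p(n)}$. In the indefinite case, let $\psi$ be the characteristic polynomial of the integer matrix $c$. Then
\[
\lim\rho^{-m}c^m=\mathrm{adj}(\rho-c)/\psi'(\rho).
\]
The algebraic integer $\rho$ and its conjugates are bounded by $h^{p(n)}$. Taking norms shows that a non-zero value at $\rho$ of an integer polynomial of degree at most $n$, with coefficients bounded by $h^{p(n)}$, is moderate. In particular, $\rho-1$ and the non-zero numbers $\theta^-(e_i)\theta^+(e_j)$ are moderate. We take for $\theta^+$ a non-zero row of the matrix formed by these numbers. Then all non-zero $\theta^\pm(e_i)$ are moderate.

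\begin{lemma}\label{lem:size}
Suppose that $B$ is mutation-acyclic. There are $s\in\{0,\frac1{n+1},\dots,\frac n{n+1}\}$ and an acyclic basis $\alpha$, reflection-equivalent to $e$, with all $\theta_s(\alpha_i)\ge h^{-p(n)}$. The entries of both transition matrices between $e$ and $\alpha$ are bounded by $h^{p(n)}$.
\end{lemma}

\begin{proof}
The negative of an acyclic basis is acyclic, so the sign of the axis does not matter. Each coset $\sigma_i+\ZZ$ is at distance less than $1/(2n+2)$ from at most one of the listed values. Choose $s$ at distance at least $1/(2n+2)$ from all $n$ cosets. Let $\alpha$ be the basis given by Proposition~\ref{prop:axis}. In the affine case $(n+1)\theta_s$ is integral, so $\theta_s(\alpha_i)\ge1/(n+1)$.

In the indefinite case put $\varphi^\pm=\rho^{\mp s}\theta^\pm$, so that $\theta_s=\varphi^++\varphi^-$. The numbers $\chi(\alpha_i,\alpha_i)$ are the $d_i$ in some order, and Lemma~\ref{lem:axis} bounds the $a_{ij}$. So the matrices of $\chi$ and $c$ in the basis $\alpha$ have entries bounded by $h^{p(n)}$. The norm argument, applied in this basis, shows that the non-zero products $\varphi^-(\alpha_i)\varphi^+(\alpha_j)$ are moderate. Since $\alpha_1=\pi_1$, we have
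\[
|\varphi^+(\alpha_1)/\varphi^-(\alpha_1)|=\rho^{2(\sigma_1-s)}\in[1,\rho^2].
\]
Hence all non-zero numbers $\varphi^\pm(\alpha_i)$ are moderate.

If $\alpha_i$ is regular, then $\varphi^\pm(\alpha_i)$ are non-negative and not both zero. Otherwise their ratio is $-\rho^{2u}$ with $|u|\ge1/(2n+2)$. Since $\rho-1$ is moderate, $\theta_s(\alpha_i)$ is moderate in both cases.

Finally, the $\alpha$-coordinates of the root $e_j$ have a common sign, so they are bounded by $|\theta_s(e_j)|/\min_i\theta_s(\alpha_i)$. The inverse of this unimodular matrix is bounded by Cramer's rule.
\end{proof}

By the lemma, there is a number $M=h^{p(n)}$ such that any integral form whose coordinates are within $1$ of those of $M\theta_s$ is positive on $\alpha$. Such a form is computed in polynomial time, by approximating the largest real root of $\psi$ in the indefinite case.

The algorithm is now as follows, for arbitrary $B$. For each of the $n+1$ values of $s$, compute this integral form and run the procedure of Proposition~\ref{prop:reduce}. Abandon a trial if an operation is undefined, or if it exceeds the polynomial time bound valid for mutation-acyclic $B$ and the value of $s$ in Lemma~\ref{lem:size}. If some trial produces a basis $\alpha$ which is acyclic after reordering, accept and return $B(\alpha)$. Otherwise reject.

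If $B$ is mutation-acyclic, some trial succeeds by Lemma~\ref{lem:size} and Proposition~\ref{prop:reduce}. Conversely, every basis produced is reflection-equivalent to $e$, so every acceptance and every output is correct by $(*)$. \qed

\subsection{Proof of Theorem~\ref{th:equiv}}

It suffices to treat connected matrices, since components can be compared in pairs. Let $B$ and $B^0$ be acyclic and mutation-equivalent. In finite type they are orientations of the same Dynkin tree \cite{FZ}, and all such orientations are related by mutations at sources and sinks.

Otherwise, note that the companion of $B$ without positive edges is strongly admissible. By Theorem~\ref{th:char}, $B^0=B(\alpha)$ and $B=B(\beta)$, up to relabeling, for two reflection-equivalent acyclic bases of one Euler form. Apply Proposition~\ref{prop:axis} to both, with the same generic point of the axis. We obtain simple systems $\alpha'$ and $\beta'$ with the same roots, and with equal or opposite sets of positive roots. Hence $\beta'=\pm\alpha'$ up to order. This proves the first assertion.

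For the second, we use a normal form from \cite{Pr}. Fix a vertex $v$ of an acyclic diagram, and mutate at sources other than $v$ until none remains. Adjacent vertices are mutated alternately and $v$ is never mutated, so this takes at most $n^2$ steps.

The result depends only on $v$ and the class under source and sink mutations. To see this, let $O$ and $O'$ be related orientations whose only source is $v$. Let $m_i$ be the number of source mutations minus the number of sink mutations at $i$, on the way from $O$ to $O'$. For $i\to j$ in $O$, the difference $m_i-m_j$ is $1$ if the edge is reversed in $O'$, and $0$ otherwise. So $m$ weakly decreases along $O$ and weakly increases along $O'$. It is both maximal and minimal at $v$, whence $O=O'$.

Given two matrices, apply Theorem~\ref{th:poly} to both. If both are mutation-acyclic, compare one normal form of the first with the $n$ normal forms of the second. These are isomorphism tests for edge-colored directed graphs, which reduce to graph isomorphism.

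Conversely, given a connected graph, subdivide each edge and make the new vertices sinks. A connected graph is determined by its subdivision. So, by the first assertion, two such quivers are mutation-equivalent exactly when the graphs are isomorphic. \qed

\subsection{Proof of Theorem~\ref{th:length}}

We use the following facts about modules over a finite-dimensional hereditary algebra. A module is \emph{rigid} if it has no self-extensions, and $\Fac M$ consists of the quotients of direct sums of copies of $M$.
\begin{enumerate}
\item[(F1)] The seeds correspond to the torsion classes $\Fac M$ with $M$ rigid. The initial seed corresponds to $0$, and mutations correspond to cover relations. If the $c$-vectors are $\beta_1,\dots,\beta_n$ in triangular order, one can choose $M$ so that the classes of its indecomposable summands are among the vectors $\pm s_{\beta_n}\cdots s_{\beta_{i+1}}(\beta_i)$ \cite{AIR,Hu,ST}.
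\item[(F2)] Let $X$ be an indecomposable rigid module. The category $X^\perp$ of modules $Y$ with $\Ext^\bullet(X,Y)=0$ is a hereditary module category with one simple object fewer. The classes $\Fac(X\oplus M)$, with $X\oplus M$ rigid, form an interval isomorphic to the corresponding poset for $X^\perp$. The isomorphism sends $\Fac(X\oplus M)$ to the class generated by the quotient of $M$ by the trace of $X$, and this quotient is rigid \cite{J}.
\item[(F3)] (Schofield's induction \cite{R2}.) An indecomposable rigid module which is not simple is a non-simple object of an exact abelian, extension-closed subcategory which is a hereditary module category with two simple objects.
\end{enumerate}

The following lemma is a quantitative form of Hubery's connectedness theorem \cite{Hu}, and it uses his normalized length.

\begin{lemma}\label{lem:distance}
Let $d=\max d_i$. If $M\in\mathcal S$ is rigid and its indecomposable summands have dimension at most $N$, then $\Fac M$ is at distance at most $(3nNd^n)^n$ from $0$.
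\end{lemma}

\begin{proof}
Let $\Delta_r(N)$ be the supremum of such distances in all iterated perpendicular subcategories of $\mathcal S$ with $r$ simple objects. Dimensions are always measured in $\mathcal S$. We have $\Delta_0=0$. Work in one such subcategory, and put $\nu(X)=\dim X/\sqrt{\dim\End X}$ for $X$ indecomposable and rigid. Here $\dim\End X$ is one of the $d_i$.

If $X$ is not simple, there is an indecomposable $Y$ with $X\oplus Y$ rigid and $\nu(Y)<\nu(X)$. Indeed, in the subcategory given by (F3), the indecomposable rigid objects form chains whose ends are simple and whose consecutive terms have rigid sum. If $a^2$ is the weight of its diagram, then $\nu(Y_{k-1})+\nu(Y_{k+1})=a\nu(Y_k)$ along a chain. For $a<2$, one neighbor of $X$ therefore has smaller $\nu$. For $a\geq2$, a chain starting at a simple object $Y_0$ has $\nu(Y_1)>a\nu(Y_0)$, so $\nu$ increases strictly along it.

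Starting from a summand $X_1$ of $M$, we obtain $X_1,\dots,X_k$ with $\nu$ strictly decreasing, all $X_i\oplus X_{i+1}$ rigid, and $X_k$ simple. Their dimensions are at most $Nd$, and $k\le nNd$. Consider the torsion classes
\[
\Fac M,\ \Fac X_1,\ \Fac(X_1\oplus X_2),\ \Fac X_2,\ \dots,\ \Fac X_k.
\]
By (F2), consecutive ones are at distance at most $\Delta_{r-1}(Nd)$, since passing to a quotient does not increase dimensions. The last one covers $0$. Thus $\Delta_r(N)\le1+2nNd\,\Delta_{r-1}(Nd)$, and the lemma follows.
\end{proof}

Now let $B$ be connected and mutation-acyclic. There is an acyclic basis $\alpha$, reflection-equivalent to $e$, in which the $e_i$ have coordinates bounded by $h^{p(n)}$. This is Lemma~\ref{lem:size} in infinite type, and in finite type all roots have bounded coordinates.

Take $B^0=B(\alpha)$. By the proof of Proposition~\ref{prop:char}(ii), the $e_i$ are the classes of a narrow sequence. By Lemma~\ref{lem:narrow}, $O(n^2)$ rotations turn them, up to a common sign, into the $c$-vectors of a seed with exchange matrix $B$. Each rotation multiplies the largest absolute value of a coordinate by at most $1+h$. By (F1), this seed corresponds to a rigid module whose summands have dimension at most $h^{p(n)}$. Lemma~\ref{lem:distance} gives the required bound. For disconnected $B$, add the bounds for the components. \qed

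\end{document}
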